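# Steady viscous roll waves of arbitrary steepness on an incline

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global branches of periodic roll waves for the two-dimensional free-boundary Navier–Stokes equations, with no kernel or transversality hypothesis on the Orr–Sommerfeld equation. The branches leave the Nusselt flow and do not close up. With surface tension, at every Reynolds number and every wavelength beyond the Rayleigh–Taylor cutoff, tilting the plane produces a branch on which the chord-arc constant of the surface tends to infinity. Every maximal slope therefore occurs. We also obtain overhanging waves. The proof combines equivariant degree theory with a priori estimates in terms of the chord-arc constant.

## 1. Introduction

A viscous film running down a plane often develops periodic travelling disturbances, called roll waves. Abraham and Wheeler [AW] recently constructed global curves of such solutions to the free-boundary Navier–Stokes equations. Their theorem assumes a kernel condition and a transversality condition on the Orr–Sommerfeld operator. They verify these for small wavenumbers outside a countable set, and for low Reynolds numbers without surface tension. Either their curve is a closed loop, or one of six quantities (seven without surface tension) blows up along it. These alternatives do not guarantee a wave of any prescribed size.

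In this paper we remove the spectral hypotheses and the loop alternative, and reduce the blow-up alternative to two terms (three without surface tension). In two settings we then show that the geometry of the surface must degenerate.

The proof counts neutral modes by a winding number, which is computed from the Orr–Sommerfeld problem at large wavespeed. Equivariant degree theory turns this count into a non-compact set of solutions. The remaining work is to determine how compactness can be lost.

### 1.1. The travelling wave problem

We use the dimensionless variables of [AW], but let gravity be a general vector $g=(g_1,g_2)$. Write $z=X+iY$. The fluid occupies the region $\Omega$ between the bed $Y=0$ and a smooth simple curve $S\subset\{Y>0\}$. Let $s$ be arclength along $S$ from left to right, $\tau=e^{i\vartheta}$ the tangent, $\nu=i\tau$ the outward normal and $\kappa=\vartheta_s$ the curvature. With $\mathbb DV=DV+(DV)^T$, the equations in a frame moving at speed $\gamma\in\mathbb R$ are

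$$
\begin{cases}
R(V\cdot\nabla)V-\Delta V+\nabla P=g,\quad \nabla\cdot V=0&\text{in }\Omega,\\
V\cdot\nu=0,\quad(\mathbb DV-PI)\nu=\sigma\kappa\nu&\text{on }S,\\
V=-\gamma e_X&\text{on }Y=0.
\end{cases}\tag{1.1}
$$

Here $R\ge0$ is the Reynolds number and $\sigma\ge0$ the surface tension. A *wave* is a solution with period $L=2\pi/k$ in $X$. Integrals, the area $|\Omega|$ and the length $|S|$ refer to one period. A wave is *trivial* if it is a Nusselt flow,

$$V=V_0(Y)e_X,\quad V_0=g_1(hY-\tfrac12Y^2)-\gamma,\quad P=g_2(Y-h),\quad S=\{Y=h\}.\tag{1.2}$$

We call a wave *normalised* if $\Omega$ is the image of $\mathbb R\times(0,1)$ under a conformal map $f$ that takes $\mathbb R$ to the bed and satisfies $f(\zeta+L)=f(\zeta)+L$. That is, the conformal mean depth [CV] equals one.

We consider two families of gravity vectors:

$$\text{(A)}\quad g=(2,-2\cot\theta),\qquad\qquad\text{(B)}\quad g=(2\sin\theta,-2\cos\theta).$$

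Family (A), with $0<\theta<\pi$, is that of [AW]. Family (B) describes tilting the plane while the fluid and the strength of gravity stay fixed. For $0<\theta<\pi$, dividing $V,P,\gamma$ by $\sin\theta$ turns a wave for (B) into a wave for (A) with parameters $R\sin\theta$ and $\sigma/\sin\theta$.

### 1.2. Orr–Sommerfeld equation

At a Nusselt flow of depth one, a disturbance with wavenumber $\xi>0$, stream function $\varphi(Y)$ and surface displacement $\hat\eta$ satisfies

$$
\begin{aligned}
&(\partial_Y^2-\xi^2)^2\varphi=i\xi R\big[V_0(\varphi''-\xi^2\varphi)+g_1\varphi\big],\qquad\varphi(0)=\varphi'(0)=0,\\
&\varphi+V_0\hat\eta=0,\qquad\varphi''+\xi^2\varphi=g_1\hat\eta\qquad\text{at }Y=1,\\
&\varphi'''-(3\xi^2+i\xi RV_0)\varphi'=i\xi(\sigma\xi^2-g_2)\hat\eta\qquad\text{at }Y=1.
\end{aligned}\tag{1.3}
$$

We also use the Reynolds–Orr number $R_E(k)$, defined by

$$\frac1{R_E(k)}=\sup_v\frac{-\int2(1-Y)v_1v_2}{\int|\nabla v|^2}.\tag{1.4}$$

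The supremum is over nonzero $L$-periodic divergence-free fields on $0<Y<1$ with $v=0$ on $Y=0$ and $v_2=0$ on $Y=1$. Section 4 gives the crude bound $R_E(k)\ge\max\{19,\sqrt2k^2\}$.

### 1.3. Statement of main results

The chord-arc constant of $S$ is

$$\mathcal K(S)=\sup_{s\ne s'}\frac{|s-s'|}{|z(s)-z(s')|}.$$

A *branch* is a continuous injective curve of normalised waves, parameterised by $t\in[0,\infty)$, along which $k,R,\sigma$ are fixed and $\theta,\gamma$ vary. We require that it start at a Nusselt flow for which (1.3) has a nonzero solution with $\xi=k$, and that its waves be nontrivial outside a discrete set of $t$.

**Theorem 1.1 (Global branch).** *Fix $k>0$ and $\sigma\ge0$, and consider family (A). There is a set $\mathcal E\subset(0,\infty)$, finite in every bounded interval, such that for each $R\in[0,\infty)\setminus\mathcal E$ there is a branch along which*

$$\mathcal K(S)+|\cot\theta|+\frac1{\sigma+\min_S|V|}\longrightarrow\infty\qquad\text{as }t\to\infty.\tag{1.5}$$

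*If $\sigma>0$ and $R<R_E(k)$, then $R\notin\mathcal E$ and $\limsup_{t\to\infty}\mathcal K(S)=\infty$.*

When the plane is tilted, there is no restriction on the Reynolds number.

**Theorem 1.2 (Tilting the plane).** *Let $0<\sigma k^2<2$, let $R\ge0$ be arbitrary, and consider family (B). There is a branch with $0<\theta\le\pi$ along which $\mathcal K(S)\to\infty$. Up to translation, only finitely many of its waves have $\theta=\pi$.*

The condition $\sigma k^2<2$ says that the film would be Rayleigh–Taylor unstable under a horizontal ceiling. It is sharp at $R=0$, where real and imaginary parts of (1.3) force $g_2=\sigma\xi^2$ at any neutral mode.

**Corollary 1.3 (Steep and overhanging waves).**

(a) *For every $\vartheta_0\in(0,\pi/2)$, the branch of Theorem 1.2 contains a wave with $\max_S|\vartheta|=\vartheta_0$. So does the branch of Theorem 1.1 when $\sigma>0$ and $R<R_E(k)$.*

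(b) *For every $k>0$ and $R\ge0$ there is an open interval of $\sigma>0$ for which family (B) has overhanging waves with $0<\theta<\pi$.*

The reduction of the blow-up alternative comes from the following estimate.

**Theorem 1.4 (A priori bounds).** *Suppose that a nontrivial normalised wave satisfies*

$$\mathcal K(S)+R+\sigma+|g|+\frac1{\sigma+\min_S|V|}\le K.$$

*Then $|\gamma|+\|\log f'\|_{C^j}+\|V\|_{C^j}+\|P\|_{C^j}\le C(j,k,K)$ for every $j$.*

The results have some limits.

- The normalisation in [AW] fixes the mass flux and lets the physical period vary. Also, our branch is a path chosen inside a connected set of solutions. We do not claim that the particular analytic curve of [AW] never closes.
- We do not prove that $\mathcal E$ is empty, or exclude $|\cot\theta|\to\infty$ in family (A) when $R\ge R_E(k)$.
- We do not show that divergence of $\mathcal K(S)$ produces a self-touching limiting wave, or that $L$ remains the minimal period.
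- The steep waves may have $\theta>\pi/2$, so that the film runs along the underside of the plane. The waves of Corollary 1.3(b) do.

### 1.4. Review of previous work

The linear theory goes back to Benjamin [Be] and Yih [Yi]. Nishida, Teramoto and Yoshihara [NTY] studied eigenvalue crossing for this flow with computer assistance. Forced viscous travelling waves were constructed by Leoni and Tice [LT], and large forced waves by Banihashemi and Nguyen [BN]. Stevenson and Tice [ST] found gravity-driven bores. The closest work is [AW], from which we take the conformal approach and the reduction of the linearised problem to (1.3). Corollary 1.3(a) is a viscous counterpart of Krasovskii's theorem for irrotational water waves [Kr].

The degree theory we use descends from Alexander and Yorke [AY]. Complex potentials and analytic continuation across the free boundary of a Stokes flow appear in Garabedian [Ga] and Richardson [Ri]. We combine them with approximately holomorphic extension in the sense of Dyn'kin [Dy]. Preserving a count of zeros along a branch is an idea of Rabinowitz [Ra].

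### 1.5. Outline of the paper

Section 2 reformulates the problem and records the results we quote. Section 3 proves a local regularity estimate, and Section 4 counts neutral modes. Section 5 proves Theorem 1.4 and studies static waves and the limit $|\cot\theta|\to\infty$. The remaining results are proved in Section 6.

## 2. Preliminaries

### 2.1. Reformulation in conformal variables

Write $V=(\Psi_Y,-\Psi_X)$ and $\omega=-\Delta\Psi$, and let $V=q\tau$ on $S$. Since $V_s=q_s\tau+\kappa q\nu$, the stress condition is equivalent to

$$\omega=2\kappa q,\qquad P=-2q_s-\sigma\kappa\qquad\text{on }S.\tag{2.1}$$

The momentum equation has the conformally invariant form

$$\nabla\big(P+\tfrac R2|V|^2-g\cdot z\big)=i\nabla\omega-R\omega\nabla\Psi.\tag{2.2}$$

Let $\mathbb T=\mathbb R/L\mathbb Z$ and $\mathcal R=\mathbb T\times(0,1)$, with coordinate $\zeta=x+iy$. Put $\psi=\Psi\circ f$ and $\log f'=\rho+i\vartheta$. Then $\vartheta$ vanishes on $y=0$ and has mean zero on $y=1$, while $e^\rho$ has mean one on $y=0$. Hence $f'$ and the flux $m=\psi|_{y=1}$ are both determined by $\Theta=m+\vartheta|_{y=1}$.

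We take the curl of (2.2), and substitute (2.1) into its tangential component on $y=1$. With $\mathsf C=|D|\coth|D|$, this gives

$$
\begin{aligned}
\Delta^2\psi&=N_1&&\text{in }\mathcal R,\\
\psi_y&=-\gamma e^\rho&&\text{on }y=0,\\
\Delta\psi&=-2\psi_y\Theta_x&&\text{on }y=1,\\
\psi_{yyy}+3\psi_{xxy}+\sigma e^\rho\Theta_{xx}-2\psi_y\mathsf C\Theta_x&=N_2&&\text{on }y=1.
\end{aligned}\tag{2.3}
$$

Here $N_1$ and $N_2$ are analytic functions of $g$, of $\log f'$ and its first derivatives, and of derivatives of $\psi$ up to orders three and two respectively. Conversely, given a solution of (2.3), equation (2.2) defines $P$ up to a constant. This constant can be chosen so that (2.1) holds, and $P$ is then periodic.

### 2.2. Functional framework

Let

$$\mathcal X=\{(\psi,\Theta)\in H^6(\mathcal R)\times H^{9/2}(\mathbb T):\ \psi|_{y=0}=0,\ \psi|_{y=1}=\operatorname{mean}\Theta\},$$

and let $w\in\mathcal X$ denote the difference from the Nusselt flow of depth one. We write (2.3) as $\mathcal F(w,\gamma,g)=0$, where $\mathcal F$ takes values in $\mathcal Y=H^2(\mathcal R)\times H^{9/2}\times H^{7/2}\times H^{5/2}$. We work in the open set $\mathcal U$ where $f$ is injective on the closed strip and $\sigma+\min|q|>0$. The map $\mathcal F$ is analytic and commutes with translations in $x$. Its zeros are smooth by Proposition 3.1 below.

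**Lemma 2.1.** *On a neighbourhood of any compact translation-invariant set of solutions in $\mathcal U$, we can write $\mathsf M\mathcal F=w-\mathcal G$. Here $\mathcal G$ and $\mathsf M$ are analytic and equivariant, $\mathcal G$ has relatively compact range, and $\mathsf M(w,\gamma,g):\mathcal Y\to\mathcal X$ is an isomorphism.*

*Proof.* For $\xi\neq0$, integrate the Fourier coefficient of $\Delta^2\psi$ against $(1+|\xi|(1-y))e^{-|\xi|(1-y)}$. Since $\psi$ is constant on $y=1$, integration by parts gives

$$(\psi_{yyy}+3\psi_{xxy})|_{y=1}=\mathsf S_1\Delta^2\psi+\mathsf S_0\psi.$$

The operator $\mathsf S_1:H^2(\mathcal R)\to H^{5/2}$ is bounded. The operator $\mathsf S_0$ consists of the zero mode and exponentially small terms from the bed, so it maps $H^5(\mathcal R)$ boundedly into every Sobolev space.

Let $\mathsf A=-\sigma e^\rho\partial_x^2+2\psi_y\mathsf C\partial_x+M$, acting from $H^{9/2}$ to $H^{5/2}$. If $\sigma>0$, its principal symbol has positive real part. By Gårding's inequality it is then invertible throughout the compact set, for a large constant $M$. If $\sigma=0$, then $\psi_y$ has one sign on $y=1$. The operator $(2\psi_y)^{-1}\mathsf A$ has index zero, and is injective because $\mathsf C\partial_x$ is skew.

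Define $(\tilde\psi,\tilde\Theta)\in\mathcal X$ by solving first

$$\mathsf A\tilde\Theta=\mathsf S_1N_1+\mathsf S_0\psi-N_2+M\Theta,$$

and then the uniquely solvable problem

$$\Delta^2\tilde\psi=N_1,\qquad\tilde\psi_y|_{y=0}=-\gamma e^\rho,\qquad\Delta\tilde\psi|_{y=1}=-2\psi_y\tilde\Theta_x.$$

Let $\mathcal G$ be $(\tilde\psi,\tilde\Theta)$ minus the Nusselt flow. It is analytic into $\mathcal X$ for the weaker norm of $H^5\times H^{7/2}$, and so it is compact on a small neighbourhood.

Finally, $\mathsf A(\Theta-\tilde\Theta)=\mathsf S_1\mathcal F_1-\mathcal F_4$, and $\psi-\tilde\psi$ solves the last problem with data $\mathcal F_1$, $\mathcal F_2$ and $\mathcal F_3-2\psi_y(\Theta-\tilde\Theta)_x$. These triangular relations define $\mathsf M$. ∎

### 2.3. Abstract bifurcation theory

We use the global bifurcation theorem of $S^1$-equivariant degree theory.

**Theorem 2.2** ([GM, EGKW]; see also [IV]). *Let the circle act orthogonally on a Hilbert space $\mathcal X$, with isotypic components $\mathcal X_0,\mathcal X_1,\dots$. Let $\mathcal G(w,\lambda)$ be a continuous, compact, equivariant map on an invariant open subset of $\mathcal X\times\mathbb R^2$, with $\mathcal G_w$ continuous and $\mathcal G(0,\lambda)=0$. Call $(0,\lambda)$ singular if $I-\mathcal G_w(0,\lambda)$ is not invertible. Assume that the singular points are isolated, and that this operator is always invertible on $\mathcal X_0$.*

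*For a singular point, let $d(\lambda)$ be the winding number of $(I-\mathcal G_w(0,\cdot))|_{\mathcal X_1}$ around a small circle about $\lambda$. Let $\mathcal Z$ consist of the singular points and the solutions of $w=\mathcal G(w,\lambda)$ with $w\ne0$. Then $\sum\pm d(\lambda)=0$ over the singular points of any compact component of $\mathcal Z$, the signs being the Leray–Schauder indices on $\mathcal X_0$.*

In our application $\lambda$ consists of $\gamma$ and the parameter along a path of gravity vectors. The set $\mathcal Z$ is closed in $\mathcal U$ by the implicit function theorem.

**Lemma 2.3.** *Suppose that the path is analytic and the singular points are isolated. Then every point of a non-compact component of $\mathcal Z$ is the start of a continuous injective curve in that component which eventually leaves every compact subset. The same holds if the path parameter is restricted to a closed interval.*

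*Proof.* By Lemma 2.1 and Lyapunov–Schmidt reduction, $\mathcal Z$ is locally homeomorphic to a closed semianalytic set. It is therefore locally compact and locally connected [BM]. The one-point compactification of the component is then a locally connected metric continuum, so it contains an arc from the given point to infinity. ∎

### 2.4. Chord-arc curves

Let $\mathcal K(S)\le K$, and let $\Omega^-$ be the component of $\mathbb C\setminus S$ on the fluid side. The following facts hold with constants depending only on $K$.

* **(C1)** The arclength parameterisation of $S$ extends to a bi-Lipschitz map $\Lambda$ of the plane which takes the lower half-plane onto $\Omega^-$ [Tu].
* **(C2)** A conformal map of the lower half-plane onto $\Omega^-$ that fixes $\infty$ extends to a quasiconformal, hence quasisymmetric, map of the plane [Po, Ch. 5].
* **(C3)** The images of a fixed rectangle or half-disc under these maps are quasidiscs. After scaling to unit diameter, they satisfy the Sobolev and Poincaré inequalities, Korn's inequality modulo rigid motions, and $\|p-\operatorname{mean}p\|_{L^2}\le C\|\nabla p\|_{H^{-1}}$ [Jo, ADM].

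We also use the Kühnau–Lehto distortion theorem [Le]. If $\phi(\zeta)=\zeta+O(1)$ is univalent in $|\zeta|>1$ and has a quasiconformal extension with complex dilatation at most $\varkappa<1$, then

$$(1-|\zeta|^{-2})^\varkappa\le|\phi'(\zeta)|\le(1-|\zeta|^{-2})^{-\varkappa}.\tag{2.4}$$

## 3. Elliptic theory

**Proposition 3.1.** *Let $S\ni0$ be a $C^3$ curve through infinity with $\mathcal K(S)\le K$. Let $(V,P)\in C^3\times C^2$ solve the bulk and surface equations of (1.1) in $\overline{\Omega^-}\cap\{|z|<1\}$. Suppose that, in this set,*

$$R+\sigma+|g|+\|V\|_{H^1}+\frac1{\sigma+\inf_S|V|}\le K.$$

*Then $\kappa$, $V$ and $P$ are smooth in $|z|<r_0(K)$, with $C^j$ norms at most $C(j,K)$.*

*Proof.* Constants depend only on $K$ and on the exponents chosen. Let $\Sigma_r$ be the lower half-disc of radius $r$, and write $y=|\operatorname{Im}\zeta|$. Map the lower half-plane conformally onto $\Omega^-$ by $Z$, fixing $0$ and $\infty$, with $\sup_{\Sigma_2}|Z|=1/2$. Put $D_r=Z(\Sigma_r)$, $\Gamma=Z([-2,2])$ and $d=\operatorname{dist}(\cdot,S)$.

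Send $-3i$ and $Z(-3i)$ to infinity by Möbius maps. Then (C2), (2.4) and Koebe's theorem give $b=b(K)\in(0,1)$ such that

$$C^{-1}y^{1-b}\le|Z'|\le Cy^{b-1},\qquad d\circ Z\asymp y|Z'|\qquad\text{in }\Sigma_2.\tag{3.1}$$

Fix $\max\{1/2,1-b\}<\beta<\alpha<1$ and $0<\varepsilon\le\min\{b/2,\alpha-\beta\}$. The radius $r$ will be decreased finitely many times.

*Step 1: complex potentials.* Regard $V$ as complex valued, so that $2\partial V=i\omega$. The momentum equation reads

$$2\bar\partial(P-g\cdot z-i\omega)=-R\big(\partial(V^2)+\bar\partial|V|^2\big).$$

Hence there is a function $F$ on $D_2$ with

$$\partial F=-\tfrac12\big(P-g\cdot z-i\omega+\tfrac R2|V|^2\big),\qquad\bar\partial F=\tfrac R4V^2.\tag{3.2}$$

The function $G=\bar F-2\bar V$ satisfies $\bar\partial G=\partial F$, so $G\,dz+F\,d\bar z=dH$ for some $H$.

On $\Gamma$, put $\tilde q=q-i\sigma/2$ and $B=\frac12\int_0(g\cdot z)\,dz$, integrating along $\Gamma$. The terms containing $R$ cancel in $dF$ along $\Gamma$, and (2.1) gives $dF=d(\tilde q\tau+B)$. After adjusting the constant in $F$,

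$$F-B=\tilde q\tau,\qquad G-\bar B=-\tilde q\bar\tau,\qquad dH=\bar B\,dz+B\,d\bar z\qquad\text{on }\Gamma.\tag{3.3}$$

The symmetric gradient of the vector field $iF$ is bounded by $C(|\omega|+|V|^2)$. Korn's inequality gives constants $c_0,c_1$ with $\|F-c_0z-c_1\|_{H^1(D_2)}\le C$.

The Dirichlet integral is conformally invariant, so the compositions of $F-c_0z-c_1$ and of $V$ with $Z$ have bounded traces in $L^2(-2,2)$. Since $F-V$ is bounded on $\Gamma$, the function $c_0Z+c_1$ is bounded in $L^2(-2,2)$. Quasisymmetry then bounds $c_0$ and $c_1$. Thus $F$ and $G$ are bounded in $L^p(D_2)$ for every $p<\infty$.

*Step 2: removing gravity and inertia.* Let $W_1$ be the convolution of $\frac R4V^2\mathbf 1_{D_2}$ with $\bar z/(\pi z)$. It is bounded in $C^{1,\alpha}$, and $\bar\partial^2(H-W_1)=0$ in $D_2$.

By (3.3) and the chord-arc condition, $(H,\bar B,B)$ is a bounded $C^{1,1}$ Whitney jet on $\Gamma$, where we take $H(0)=0$. Whitney's extension theorem gives $W_2$, bounded in $C^{1,\alpha}$ and smooth off $\Gamma$, with $|D^2W_2|\le Cd^{\alpha-1}$, such that $W_1+W_2$ has this jet. Set

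$$\Phi=H-W_1-W_2,\qquad T=\bar\partial\Phi,\qquad T_0=\bar\partial(H-W_1)-\bar\partial W_2(0).$$

Then $\Phi=0$ and $T=\tilde q\tau$ on $\Gamma$. The function $T_0$ is holomorphic, and $T-T_0$ is bounded in $C^\alpha$ and vanishes at $0$. Interior estimates for the biharmonic function $\nabla(H-W_1)$, which is bounded in every $L^p$, give

$$|\nabla\Phi|+|T_0|\le Cd^{-\varepsilon},\qquad|\Phi|\le Cd^{1-\varepsilon},\qquad|\bar\partial T|\le Cd^{\alpha-1}\qquad\text{in }D_r.\tag{3.4}$$

*Step 3: a lower bound for $T$.* There are $\delta=\delta(K)>0$ and $\lambda\in\{i,1,-1\}$ with $\operatorname{Re}(\lambda\tilde q)\ge4\delta$ on $\Gamma$. Indeed, either $\sigma\ge1/(2K)$, or $q$ has one sign and $|q|\ge1/(2K)$.

Choose $r$ so that $|T-T_0|\le\delta$ in $D_r$. The function

$$v=\frac{3\delta}{|Z'|}-\operatorname{Re}\frac{\lambda\,T_0\circ Z}{Z'}$$

is subharmonic in $\Sigma_r$ and nonpositive on the diameter. By (3.1) and (3.4), $v\le C/y$. For $\zeta\in\Sigma_{r/2}$ and $\zeta'$ on the semicircle, the Poisson kernel of $\Sigma_r$ is at most $Cy(\zeta)y(\zeta')$. Hence $v\le Cy$ in $\Sigma_{r/2}$, and so

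$$|T_0\circ Z|\ge3\delta-Cy|Z'|\ge3\delta-Cy^b.$$

After decreasing $r$, we have $|T|\ge\delta$ in $D_r$.

*Step 4: reflection.* The function $\Xi=\bar z-\Phi/T$ equals $\bar z$ on $\Gamma$, and

$$|\bar\partial\Xi|=|\Phi\,\bar\partial T/T^2|\le Cd^\beta.$$

Extend $Z$ continuously to the upper half-disc by $Z(\zeta)=\overline{\Xi(Z(\bar\zeta))}$. The extension is bounded, and $|\bar\partial Z(\zeta)|\le Cy^\beta|Z'(\bar\zeta)|^{1+\beta}$.

Suppose that $|Z'|\le Cy^{b'-1}$ in $\Sigma_r$ for some $b'\in(0,1]$. Then $|\bar\partial Z|\le Cy^{(1+\beta)b'-1}$, and the Cauchy–Pompeiu formula gives

$$|Z''|\le Cy^{(1+\beta)b'-2}\qquad\text{in }\Sigma_{r/2}.$$

Integration improves $b'$ to $\min\{1,(1+\beta)b'\}$, where we decrease $b'$ slightly if $(1+\beta)b'=1$. Starting from $b$, we reach $b'=1$ in finitely many steps. One more step bounds $Z'$ in $C^\beta$.

Now (3.1) gives $|Z'(0)|\ge C^{-1}y^{1-b}-Cy^\beta$ for all small $y$. Since $\beta>1-b$, this bounds $|Z'(0)|$ from below. Therefore $\chi=\log Z'$ is bounded in $C^\beta(\Sigma_r)$.

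*Step 5: Hölder bounds for $F$ and $G$.* On the diameter, $\operatorname{Im}(T\circ Z/Z')=-\sigma/(2|Z'|)$. So the holomorphic function $T_0\circ Z/Z'$ is bounded in $L^2$ and has imaginary part bounded in $C^\beta$ there. It follows that $T_0$, and hence $F$, is bounded in $C^\beta(D_r)$.

By (3.3), $q$ and $G$ are then bounded in $C^\beta$ along the surface. Also $\bar\partial(G-\partial W_1)=T_0'=O(d^{\beta-1})$ is bounded in $L^p$ for some $p>2$. Subtracting its Cauchy transform leaves a holomorphic function with Hölder boundary values. Hence $G$ is bounded in a Hölder space near $0$.

*Step 6: higher regularity.* In the variable $\zeta$, with $\vartheta=\operatorname{Im}\chi$ and $V=(F-\bar G)/2$, we have

$$\bar\partial\chi=0,\qquad\bar\partial F=\tfrac R4V^2\overline{Z'},\qquad\bar\partial G-e^{-2i\vartheta}\partial F=0.$$

Differentiating (3.3) gives the boundary conditions

$$e^{-i\vartheta}F_x+e^{i\vartheta}G_x-2i\tilde q\,\vartheta_x=(g\cdot Z)|Z'|,\qquad\operatorname{Im}(e^{-i\vartheta}F_x)-q\vartheta_x=0.$$

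We regard this as a linear elliptic problem for $(\chi,F,G)$ with Hölder coefficients.

To check the complementing condition, freeze the coefficients and take $\xi>0$. The boundary values of a decaying homogeneous solution are $(c_1,c_2,c_3)e^{-i\xi x}$. In the first boundary condition, the coefficient of $e^{i\xi x}$ is a nonzero multiple of $\tilde q\bar c_1$, so $c_1=0$. The second condition gives $c_2=0$, and the first then gives $c_3=0$. This is uniform because $4\delta\le|\tilde q|\le C$.

The Schauder estimates of [ADN, Theorem 9.3] now bound all derivatives inductively, and (3.2) bounds $P$. ∎

## 4. Linear theory around Nusselt shear flow

### 4.1. Reduction to Orr–Sommerfeld

On functions independent of $x$, the linearisation of (2.3) at $w=0$ prescribes $\psi''''$, $\psi'(0)$, $\psi''(1)$ and $\psi'''(1)$, with $\psi(0)=0$. It is invertible.

On the mode $\xi=nk$ with $n\ge1$, write the perturbations of $\Theta$ and $\psi$ as

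$$i\xi\hat\eta,\qquad\varphi+V_0\hat\eta\,\frac{\sinh\xi y}{\sinh\xi}.$$

As in [AW], the linearised equations become (1.3). Solving the differential equation from the bed reduces them to a $3\times3$ matrix acting on $(\varphi''(0),\varphi'''(0),\hat\eta)$. Its determinant is entire in all parameters and has the form

$$\mathcal D_n=\mathcal A_n(\gamma,g_1,R)+g_2\,\mathcal B_n(\gamma,g_1,R).$$

The coefficient $\mathcal B_n$ vanishes exactly when there is a nonzero solution of the *lid problem*, which is (1.3) with $\hat\eta=0$ and the last condition omitted.

These reductions, like $\mathsf M$ in Lemma 2.1, are isomorphisms depending continuously on the parameters. So $d(\lambda)$ in Theorem 2.2 is, up to sign, the index of $\lambda$ as a zero of the map $\mathcal D_1:\mathbb R^2\to\mathbb C$. Since $\mathcal G_w$ is compact, only finitely many $\mathcal D_n$ vanish near any point of $\mathcal U$. We have proved the following.

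**Lemma 4.1.** *Suppose that, along a continuous path of gravity vectors, each $\mathcal D_n$ has isolated real zeros. Then the indices of the zeros of $\mathcal D_1$ in any compact component of $\mathcal Z$ have an even sum.*

### 4.2. Counting neutral modes

Allow $\gamma$ and $g_2$ to be complex. Multiply the differential equation in (1.3) by $\bar\varphi$, integrate and take real parts. This gives

$$
\begin{aligned}
&Q+\xi R\operatorname{Im}\gamma\int_0^1(|\varphi'|^2+\xi^2|\varphi|^2)+\xi\operatorname{Im}\big[(\sigma\xi^2-g_2)\overline{V_0(1)}\big]|\hat\eta|^2\\
&\qquad=g_1\operatorname{Re}\big(\hat\eta\,\overline{\varphi'(1)}\big)+\xi R\operatorname{Im}\int_0^1V_0'\varphi'\bar\varphi,
\end{aligned}\tag{4.1}
$$

where $Q=\int_0^1(|\varphi''+\xi^2\varphi|^2+4\xi^2|\varphi'|^2)$ is equivalent to $\|\varphi\|_{H^2}^2$.

The identity also holds for the lid problem. Comparing it with (1.4) shows that, for $g_1=2$,

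$$\mathcal B_n\ne0\qquad\text{if }\operatorname{Im}\gamma\ge0\text{ and }R<R_E(nk).\tag{4.2}$$

When $\varphi(1)=0$ we have $Q=\|\varphi''\|^2+2\xi^2\|\varphi'\|^2+\xi^4\|\varphi\|^2$ and $\|\varphi'\|\ge\pi\|\varphi\|$. We also have $\|\varphi''\|^2\ge20\|\varphi'\|^2$, the best constant being the square of the first positive root of $\tan x=x$. So

$$Q\ge2\xi\max\{\pi\sqrt{40},\sqrt2\xi^2\}\|\varphi'\|\|\varphi\|.$$

Since $|V_0'|\le2$, this proves $R_E(k)\ge\max\{19,\sqrt2k^2\}$.

**Lemma 4.2.** *Fix $n$, and let $R\ge0$ and $g_1\in\mathbb R$ be bounded. If $|\gamma|$ is large and $\operatorname{Im}\gamma\ge0$, then $\mathcal B_n\ne0$. Moreover $\mathcal D_n\ne0$, provided that either $g_2$ is real and bounded, or $\gamma$ is real and $\gamma\operatorname{Im}g_2\ge0$.*

*Proof.* Otherwise there are solutions with $|\gamma|\to\infty$ and $Q=1$. Then $\hat\eta=O(1/|\gamma|)$, and the left side of (4.1) is at least $1-o(1)$.

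If $R\to0$ along a subsequence, the right side tends to zero. If not, divide the differential equation by $R\gamma$. Any weak $H^2$ limit satisfies $\varphi''=\xi^2\varphi$ and $\varphi(0)=\varphi'(0)=0$, so it vanishes. The right side again tends to zero, a contradiction. ∎

**Lemma 4.3.** *Let $\mathcal D(\gamma,t)$ be entire and let $J$ be a real interval. Suppose that the zeros with $t\in J$ and $\operatorname{Im}\gamma\ge0$ are bounded locally uniformly in $t$, and that there are none for some $t_0\in J$. Then the zeros in $\mathbb R\times J$ are isolated.*

*Proof.* Let $W$ be the set of non-isolated points of the complex analytic set $\{\mathcal D(\gamma,t)=\overline{\mathcal D(\bar\gamma,\bar t)}=0\}$. It is empty or a closed analytic curve.

If $(\gamma,t)\in W$ and $t\in J$, then both $\gamma$ and $\bar\gamma$ are zeros of $\mathcal D(\cdot,t)$. Hence $\gamma$ is locally bounded and $t\ne t_0$. In particular $t$ is not constant on any irreducible component through such a point, so the projection onto $t$ is open there. The projection of $W$ therefore meets $J$ in an open and closed set omitting $t_0$, which must be empty. ∎

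**Proposition 4.4.**

(a) *If $g_1=0$, the only real zero of $\mathcal D_n$ is $(\gamma,g_2)=(0,\sigma n^2k^2)$. It has index $\pm1$.*

(b) *There is a set $\mathcal E\subset[R_E(k),\infty)$, finite in bounded intervals, with the following property. For $R\notin\mathcal E$ and $g_1=2$, each $\mathcal D_n$ has finitely many real zeros $(\gamma,g_2)$, and their indices sum to $\pm1$.*

(c) *In family (B), the real zeros $(\gamma,\theta)$ of each $\mathcal D_n$ are isolated. If $\sigma k^2<2$, then $\mathcal D_1$ has finitely many zeros with $0<\theta<\pi$, and their indices sum to $\pm1$.*

*Proof.* First fix $g_1$ and suppose that $\mathcal B_n$ has no real zeros. Then $\mathcal D_n=\mathcal B_n\,(g_2-\beta(\gamma))$, with $\beta$ analytic on $\mathbb R$. By Lemma 4.2, $\gamma\operatorname{Im}\beta(\gamma)<0$ for large $|\gamma|$.

So $\operatorname{Im}\beta$ has finitely many zeros and an odd number of sign changes. These zeros correspond to the real zeros of $\mathcal D_n$. The indices alternate between $1$ and $-1$ at the sign changes and vanish at the other zeros. Hence their sum is $\pm1$.

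(a) If $g_1=0$ and $\gamma,g_2$ are real, (4.1) gives $\varphi=0$. Thus $\mathcal B_n\neq0$, and (1.3) reduces to $\gamma\hat\eta=(\sigma\xi^2-g_2)\hat\eta=0$.

(b) Let $\mathcal E$ be the set of $R$ for which some $\mathcal B_n$ has a real zero. Apply Lemma 4.3 with $t=R$ and $t_0=0$, using Lemma 4.2 and (4.2). Each $n$ contributes finitely many values in a bounded interval. These values are at least $R_E(nk)\ge R_E(k)$, and $R_E(nk)\to\infty$.

(c) At $\theta=0$, identity (4.1) excludes zeros with $\operatorname{Im}\gamma\ge0$, so Lemma 4.3 applies with $t=\theta$. Now deform $g$ through $(2\epsilon\sin\theta,-2\cos\theta)$, $0\le\epsilon\le1$. By Lemma 4.2 and (a), $\mathcal D_1$ never vanishes on the boundary of a large rectangle $[-C,C]\times[0,\pi]$. At $\epsilon=0$ the rectangle contains the single zero from (a), because $\sigma k^2<2$. ∎

## 5. Uniform estimates

### 5.1. A priori estimate

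Consider normalised waves with $\mathcal K(S)+R+|g_1|\le K$. Until Proposition 3.1 is used, the constants depend only on $k$ and $K$, and not on $g_2$ or $\sigma$.

By reflection, $f$ is univalent in $|y|<1$. On $\mathbb R$, its derivative is periodic with mean one. Koebe's distortion and one-quarter theorems give $\min_SY\ge c(k)>0$. Since $\operatorname{Im}f$ has mean one on $y=1$, we also have $\min_SY\le1\le\max_SY$. Finally, $|S|\le KL$.

Extend fields that vanish on the bed by zero below it. Then (C1) and (C3) give uniform Korn, Sobolev and $H^{1/2}(S)$ trace inequalities for such fields.

Test (1.1) with $U=V+\gamma e_X$. We have $U\cdot\nu=-\gamma\sin\vartheta$, so $\int_S\kappa\,U\cdot\nu=0$ and $\int_\Omega U_2=\int_SY\,U\cdot\nu=0$. As in [AW], it follows that $\frac12\int|\mathbb DU|^2=g_1\int U_1$. Hence

$$\|U\|_{H^1}\le C.\tag{5.1}$$

We now compare the wave with the Nusselt flow (1.2) of depth $h=|\Omega|/L$. Put

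$$\eta=Y-h,\quad u=V-V_0e_X,\quad p=P-g_2\eta,\quad A=\max_S|\eta|,\quad E=\|u\|_{H^1}\le C.$$

Let $\mathsf J$ be the matrix that exchanges the two coordinates, and let $\Pi=\sigma\kappa+g_2\eta$. Then

$$
\begin{aligned}
&R(V\cdot\nabla u+V_0'u_2e_X)-\Delta u+\nabla p=0,\quad\nabla\cdot u=0&&\text{in }\Omega,\\
&u\cdot\nu=V_0\sin\vartheta,\quad(\mathbb Du-pI)\nu=\Pi\nu+g_1\eta\,\mathsf J\nu&&\text{on }S.
\end{aligned}\tag{5.2}
$$

Suppose $A\le h/2$. Let $\varpi(Y)$ equal $g_1\eta^2/2$ for $Y\ge h-A$, and continue it linearly to the value $0$ at $Y=0$. Then $\|\varpi\|_{H^1(\Omega)}\le CA^{3/2}$.

Test (5.2) with $u-\varpi e_X$. Its normal component on $S$ is $V_0(h)\sin\vartheta$, and $\int_S\Pi\sin\vartheta=0$. Also $\int(V\cdot\nabla u_1)\varpi=-\int u_1u_2\varpi'$. Therefore, uniformly in $\gamma$,

$$\mathcal Q:=\frac12\int_\Omega|\mathbb Du|^2+R\int_\Omega V_0'u_1u_2=g_1\int_S\eta\,u\cdot\mathsf J\nu+O(A^{3/2}E+A^3).\tag{5.3}$$

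**Lemma 5.1.** *Nontrivial waves satisfy $|\gamma|\le C$.*

*Proof.* Suppose $|\gamma|\to\infty$ along a sequence. Since $\int_S|\sin\vartheta|\ge A$, the kinematic condition in (5.2) gives $|\gamma|A\le CE$. So $E>0$, $A\to0$ and $h\to1$, and (5.3) gives $\mathcal Q=o(E^2)$.

Along a subsequence, $R\to R_*$ and $u/E$ converges weakly in $H^1$, locally in $0\le Y<1$, to a field $v$. By the uniform $L^4$ bound, $E^{-2}\int V_0'u_1u_2$ converges to the corresponding integral for $v$.

Taking the curl of (5.2) and dividing by $\gamma E$ gives $R_*\Delta v_2=0$. On the bed, $v_2$ and $\partial_Yv_2=-\partial_Xv_1$ vanish. Hence $R_*v_2=0$, mode by mode. It follows that $\|\mathbb Du\|_{L^2}=o(E)$, contradicting Korn's inequality. ∎

*Proof of Theorem 1.4.* By (5.1) and Lemma 5.1, $\|V\|_{H^1}\le C$. Proposition 3.1, applied on discs of radius $c(k)$, bounds $\kappa,V,P$ and their derivatives near $S$. Classical estimates for the steady two-dimensional Navier–Stokes equations give the bounds in the interior and at the bed.

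The domain is now uniformly smooth, and $\operatorname{Im}f^{-1}$ is harmonic with boundary values $0$ and $1$. Schauder estimates bound its derivatives. Harnack's inequality and Hopf's lemma bound $|(f^{-1})'|$ from below on the boundary, and the minimum principle does so inside. This bounds $\log f'$. ∎

A limit of such maps $f$ is injective on the closed strip, by Hurwitz's theorem and the chord-arc bound. Thus, for fixed $R$ and $\sigma$, the waves in Theorem 1.4 form a relatively compact subset of $\mathcal U$.

### 5.2. Static waves

If $g_1=0$, the energy identity gives $U=0$. Then $\Pi$ is constant, and the constant is zero because $\int_S\Pi\,dX=0$. So a nontrivial wave has $\gamma=0$ and $\sigma\kappa+g_2\eta=0$. For $g_2<0$ this fails at a highest point of $S$. For $\sigma,g_2>0$ the surface is one of Euler's elasticae.

**Lemma 5.2.** *There is $\mu_*\in(1/\sqrt2,1)$ with the following property. Let $\lambda,\mu>0$, and let a curve satisfy $\lambda^2\kappa+\eta=0$, with $\vartheta=0$ and $|\eta|=2\lambda\mu$ at $s=0$. It is simple if and only if $\mu<\mu_*$.*

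*In that case $\vartheta$ is periodic with simple zeros, and $\max|\vartheta|=2\arcsin\mu$. The minimal period in $X$ is $\lambda\mathcal L(\mu)$, where $\mathcal L$ decreases strictly from $2\pi$ to a positive limit as $\mu$ goes from $0$ to $\mu_*$.*

*Proof.* The equation has the first integral $\sin^2(\vartheta/2)+\eta^2/(4\lambda^2)=\mu^2$. Take $X(0)=0$, so that $X$ is odd and $\eta$ is even in $s$.

If $\mu\ge1$, then $|\vartheta|$ increases from $0$ towards $\pi$ while $|\vartheta_s|$ decreases. So $X=\int\cos\vartheta\,ds$ returns to zero at some $s_0>0$, and $z(s_0)=z(-s_0)$.

If $\mu<1$, the curve is

$$X=\lambda x_\mu(t),\qquad\eta=\pm2\lambda\mu\cos t,\qquad x_\mu(t)=\int_0^t\frac{1-2\mu^2\sin^2t'}{\sqrt{1-\mu^2\sin^2t'}}\,dt'.$$

The integrand is even and $\pi$-periodic, so the curve is simple exactly when $x_\mu>0$ on $(0,\pi]$. The integrand decreases with $\mu$ and is nonnegative for $\mu\le1/\sqrt2$, while $x_\mu(\pi)\to-\infty$ as $\mu\to1$. This gives $\mu_*$, with $\mathcal L=2x_\mu(\pi)$. Finally, $x_{\mu_*}\ge0$ on $[0,\pi]$ and $x_{\mu_*}'(\pi)=1$, so $x_{\mu_*}(\pi)>0$. ∎

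### 5.3. Nearly horizontal planes

Fix $k$, $K$, $\sigma>0$, $R<R_E(k)$ and $g_1=2$, and put $\ell=|g_2|^{-1/2}$. Let $N$ be the number of points in one period of $S$ at which $\tau=e_X$.

**Proposition 5.3.** *There is $\ell_0>0$ such that nontrivial normalised waves with $\mathcal K(S)\le K$ and $\ell<\ell_0$ have the following properties.*

(a) *$g_2>0$, and $\kappa\ne0$ wherever $\tau=e_X$.*

(b) *$N\to\infty$ as $\ell\to0$.*

(c) *If a sequence of such waves converges to a Nusselt flow with parameter $\ell>0$, then eventually $|\pi N-L/(\ell\sqrt\sigma)|<1$.*

*Proof.* We write $\lesssim$ for inequalities with constants independent of the wave and of $\ell$. By Lemma 5.1, $|\gamma|+\|V\|_{H^1}\lesssim1$. The aim is to show that $S$ is very close to an elastica, relative to its amplitude.

*Step 1: the amplitude is small.* Follow the images under $\Lambda$ of vertical rays, from a highest point of $S$ into $\Omega^-$ and from a lowest point into its complement. Where they cross the middle height of $S$, we find two discs of radius $r\asymp A$ at equal heights. One lies in $\Omega$ and the other lies above $S$.

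Take a periodic function $\chi$, vanishing near the bed, such that $\chi_X$ is the difference of two equal bumps of height one on these discs. Let $v=(\chi_Y,-\chi_X)$. Then $\|v\|_{C^1}\lesssim1/r$ and $|\int_\Omega v_2|\asymp r^2$. The identity

$$\int_\Omega(\mathbb DV-RV\otimes V):\nabla v+\sigma\int_S\tau\cdot v_s=\int_\Omega g\cdot v$$

gives $|g_2|r^2\lesssim1/r$. Hence $A\lesssim\ell^{2/3}$, and $h\to1$ as $\ell\to0$.

*Step 2: energy estimates.* Let $\phi$ be the stream function of $u$. We claim that, for some $C$ and all small $A$,

$$E^2/C\le\mathcal Q+C(\operatorname{osc}_S\phi)^2.$$

Otherwise there is a sequence with $A\to0$, $\operatorname{osc}_S\phi=o(E)$ and $\limsup\mathcal Q/E^2\le0$. The functions $\phi/E$ are uniformly Hölder continuous. So a weak limit $v$ of $u/E$ satisfies $v_2=0$ on $Y=1$, and

$$\int|\nabla v|^2+R\int2(1-Y)v_1v_2\le0.$$

Since $R<R_E(k)$, we get $v=0$. Then $\|\mathbb Du\|_{L^2}=o(E)$, contradicting Korn's inequality.

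On $S$, the function $\phi+\int_0^YV_0$ is constant. The function $I(s)=\int_0^s\eta\nu\,ds$ is periodic by the choice of $h$, and $\|I\|_{H^{1/2}}^2\lesssim A\max|I|$. The surface integral in (5.3) is at most $CE\|I\|_{H^{1/2}}$. Therefore

$$E\lesssim(A\max|I|)^{1/2}+A^{3/2}+A\max_S|V_0|.\tag{5.4}$$

In particular $E\lesssim A$, so $A>0$.

We also need $\|p\|_{L^2}\lesssim E$ on a fixed neighbourhood of $S$. Up to a constant in $p$, this follows from (5.2) and (C3), applied on the image under $\Lambda$ of a thin rectangle. To bound the constant, test (5.2) with $\chi(Y)e_Y$, where $\chi$ is a cutoff equal to one near $S$. The surface term vanishes, since $\int_S\Pi\,dX=\int_S\eta\,dY=0$. This leaves $|\int p\chi'|\lesssim E$.

*Step 3: estimates at scale $\ell$.* Dilate space by $1/\ell$, and put

$$\tilde\eta=\eta/\ell,\quad\tilde\kappa=\ell\kappa,\quad\tilde p=\ell p,\quad a=A/\ell,\quad\tilde\Pi=\ell\Pi=\sigma\tilde\kappa+(\operatorname{sgn}g_2)\tilde\eta.$$

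Derivatives and norms in this step refer to the dilated variables. On unit discs centred on $S$, Sobolev embedding and Step 2 give

$$\|u\|_{L^2}+\|\tilde p\|_{L^2}\lesssim\ell^{-1/16}E\lesssim\min\{1,a\}.\tag{5.5}$$

So Proposition 3.1 applies. It bounds $\tilde\kappa$ and $V$, with all derivatives, in a layer of fixed width.

Combine (5.2) with $\nu\cdot V_s=\kappa q$. In the dilated variables, the two expressions

$$\tau\cdot\mathbb Du\,\nu,\qquad\sigma\,\nu\cdot u_s-q(\nu\cdot\mathbb Du\,\nu-\tilde p)$$

each equal $\tilde\eta$ times a function with uniformly bounded derivatives of all orders.

These boundary operators satisfy the complementing condition for the Stokes system. Indeed, a decaying half-plane mode with no shear stress is determined by $u_2$ on the boundary, and has normal stress $2|\xi|u_2$. The second operator therefore has symbol $i\sigma\xi-2q|\xi|\ne0$.

Write $|\cdot|_j$ for the $C^{j,1/2}$ norm on the layer or on $S$. Schauder estimates and (5.5) give $|u|_{j+1}+|\tilde p|_j\lesssim|\tilde\eta|_j+a$ for $j\ge1$. Moreover,

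$$\tilde\Pi=\nu\cdot\mathbb Du\,\nu-\tilde p-2\ell^2\tilde\eta\,\nu\cdot\mathsf J\nu,\qquad\tilde\eta''=\tilde\kappa\cos\vartheta.$$

Hence $|\tilde\eta|_{j+2}\lesssim|\tilde\eta|_j+a$. Since $\max|\tilde\eta|=a$, interpolation bounds all these norms by $C_ja$. Interpolating once more with (5.5), for large $j$, gives the following for each $\beta\in\{1,5/4\}$:

$$E\lesssim a\ell^\beta\quad\Longrightarrow\quad\max_S\big(|u|+|\tilde\Pi|\big)\lesssim a\ell^{\beta-1/8}.\tag{5.6}$$

*Step 4: improving the exponent.* The case $\beta=1$ applies by Step 2. Put the origin of arclength at a point where $|\tilde\eta|=a$. There $\tau=e_X$ and $\tilde\kappa\tilde\eta\le0$. If $g_2<0$, then $|\tilde\Pi|\ge a$ at this point, contradicting (5.6).

So $g_2>0$ and $\sigma|\tilde\kappa(0)|\ge a/2$. In particular $a\lesssim1$. Since $|\tilde\eta'''|\lesssim a$, there is a nearby point where $|\sin\vartheta|=|\tilde\eta'|\gtrsim a$. The kinematic condition there, together with $\operatorname{osc}_SV_0\le A^2$, gives $\max_S|V_0|\lesssim\ell^{7/8}$.

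Next, $|\sin\vartheta|\lesssim a$ and continuity imply $|\tau-e_X|\lesssim a$. In the original variables $g_2I_s=\Pi\nu-\sigma\tau_s$, so $\max|I|\lesssim a\ell^{15/8}$. Now (5.4) gives $E\lesssim a\ell^{5/4}$, and (5.6) yields

$$\sigma\vartheta'+\tilde\eta=O(a\ell^{9/8}),\qquad\tilde\eta'=\sin\vartheta.\tag{5.7}$$

Here primes denote derivatives in dilated arclength, for which one period has length $|S|/\ell\lesssim1/\ell$.

*Step 5: counting.* By (5.7), the derivative of $\sigma(1-\cos\vartheta)+\tilde\eta^2/2$ is $O(a^2\ell^{9/8})$. Hence, on all of $S$,

$$\sigma(1-\cos\vartheta)+\tfrac12\tilde\eta^2=\tfrac12a^2\big(1+O(\ell^{1/8})\big).\tag{5.8}$$

Where $\tau=e_X$ we therefore have $|\tilde\eta|\ge a/2$, and so $\kappa\ne0$. This proves (a).

Let $\ell\to0$ along a sequence with $a\to a_*$, and choose the angle so that $\vartheta(0)=0$. If $a_*>0$, the dilated curves converge locally to an elastica. It is simple by the chord-arc bound, so Lemma 5.2 applies. If $a_*=0$, then $\vartheta/a$ converges locally to a nonzero sine function. In either case the limit has infinitely many simple zeros, which proves (b).

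In the setting of (c), $a\to0$ and $|S|\to L$. By (5.7) and (5.8), the vector $(\sqrt\sigma\,\vartheta,\tilde\eta)$ rotates with angular speed $\sigma^{-1/2}+O(\ell^{9/8}+a^2)$. Its total rotation over one period is $\pi N$, and (c) follows. ∎

## 6. Proof of main results

In a component of $\mathcal Z$ containing more than one point, every singular point is a limit of nontrivial waves. So the compactness given by Theorem 1.4 applies to the whole component.

### 6.1. The global branch

*Proof of Theorem 1.1.* Take $\mathcal E$ from Proposition 4.4(b).

If $\sigma=0$, the Nusselt flows with $\gamma=1$ lie outside $\mathcal U$. In that case we add to $\mathcal E$ the zeros of the real-analytic function $R\mapsto\operatorname{Im}(\mathcal A_1\overline{\mathcal B_1})|_{\gamma=1}$. This function is nonzero at $R=0$. Indeed, for $R=0$ and $\gamma=1$, all conditions in (1.3) but the last make $\varphi/\hat\eta$ a nonzero real multiple of

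$$\sinh k\,(\sinh kY-kY\cosh kY)+(k\cosh k-\sinh k)\,Y\sinh kY.$$

For this function $\varphi'''(1)-3k^2\varphi'(1)=-2k^4$, so the last condition cannot hold with $g_2$ real.

For $R\notin\mathcal E$, all real zeros of $\mathcal D_1$ lie in $\mathcal U$, and their indices have an odd sum. By Lemma 4.1, one of them belongs to a non-compact component of $\mathcal Z$. Lemma 2.3 gives a branch that starts there and leaves every compact set. Theorem 1.4 then implies (1.5).

Now let $\sigma>0$ and $R<R_E(k)$, and suppose that $\mathcal K(S)$ is bounded on the branch. Then $|g_2|\to\infty$. For large $t$, Proposition 5.3(a) shows that $N$ is locally constant at nontrivial waves. By part (c), it has the same value on both sides of each trivial wave. So $N$ is eventually constant, contradicting part (b). ∎

### 6.2. Tilting the plane

A branch for family (B) could end at a static wave with $\theta=\pi$. To handle this, we continue the path of gravity vectors beyond $\theta=\pi$ along the half-line $g_1=0$, $g_2\ge2$. By Proposition 4.4(a) and (c), Lemma 4.1 applies to the extended path.

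By Section 5.2, a nontrivial wave on this half-line with minimal period $L/n$ is an elastica with

$$\mathcal L(\mu)=\frac{2\pi}n\sqrt{\frac{g_2}{\sigma k^2}},\qquad0<\mu<\mu_*.\tag{6.1}$$

Its height above the bed is determined by the normalisation, since the conformal modulus increases strictly from $0$ to $\infty$ as the curve is raised. For given $n$ and $g_2$, the wave is thus unique up to translation.

Let $\mathcal S_n$ consist of these waves, together with the singular point $(\gamma,g_2)=(0,\sigma n^2k^2)$ if it lies on the half-line. The sets $\mathcal S_n$ are closed and disjoint. They form a locally finite family because $\mathcal L$ is bounded below.

By (6.1), $\mu$ decreases to zero as $g_2$ increases to $\sigma n^2k^2$. So if $\mathcal S_n$ meets $g_2=2$, then $\mu$ stays away from $\mu_*$ on $\mathcal S_n$, and $\mathcal S_n$ is compact by Theorem 1.4.

*Proof of Theorem 1.2.* The set $\mathcal Z$ has no point with $\theta=0$, by Section 5.2 and Proposition 4.4(a). Let $\mathcal Z_0$ be its part over the semicircle $0\le\theta\le\pi$.

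Let $\mathcal C$ be a compact component of $\mathcal Z_0$, and adjoin the sets $\mathcal S_n$ that meet it. Each $\mathcal S_n$ meets $\mathcal Z_0$ in at most one translation orbit, so the result is a compact union of components of $\mathcal Z$. Since $\sigma k^2<2$, the determinant $\mathcal D_1$ has no zero on the half-line. By Lemma 4.1, the indices of its zeros in $\mathcal C$ have an even sum.

By Proposition 4.4(c), the total over $\mathcal Z_0$ is odd. So some zero of $\mathcal D_1$ lies in a non-compact component of $\mathcal Z_0$. Lemma 2.3 provides a branch, and Theorem 1.4 gives $\mathcal K(S)\to\infty$ because $|g|=2$. Only finitely many $\mathcal S_n$ meet $\theta=\pi$, which proves the last assertion. ∎

*Proof of Corollary 1.3.* (a) The quantity $\max_S|\vartheta|$ is continuous along the branch and vanishes at $t=0$. If it stayed below $\vartheta_0<\pi/2$, then $\mathcal K(S)\le\sec\vartheta_0$ throughout, a contradiction.

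(b) Choose $\mu\in(1/\sqrt2,\mu_*)$, and define $\sigma$ by (6.1) with $n=1$ and $g_2=2$. Then $\sigma k^2>2$, the set $\mathcal S_1$ is compact, and its wave at $\theta=\pi$ overhangs. The set $\mathcal S_1$ contains exactly one zero of $\mathcal D_1$, and that zero has index $\pm1$.

By Lemma 4.1, $\mathcal S_1$ is not open in $\mathcal Z$. The other sets $\mathcal S_n$ and the singular points cannot accumulate on it. Hence nontrivial waves with $\theta<\pi$ converge to a translate of the overhanging wave, and they eventually overhang too. ∎
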